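\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
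\newcommand{\TR}{\mathrm{TR}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\can}{\mathrm{can}}

\title{The telescope conjecture in coheight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L_{T(n)}L_{T(n+1)}\bS\to L_{K(n)}L_{K(n+1)}\bS$ is not an equivalence for any prime $p$ and any $n\ge 1$. Thus the failure of the telescope conjecture at height $n+1$ is still visible at height $n$. When $n\ge 2$, we show that the source is not even $K(n)$-local. When $n=1$, we show that the $T(2)$-local sphere has infinite-dimensional $K(1)$-homology, so the telescopic analogue of strong chromatic splitting fails at height two. The proofs detect an explicit infinite family of classes in degree one, using a torsion-freeness theorem for the motivic cohomology of $\TR(\BP{n})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

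Chromatic homotopy theory assembles the $p$-local sphere from layers, one for each height. The layers can be defined using the Morava K-theories $K(n)$, or using the telescopes $T(n)$ of $v_n$-self maps of finite complexes. In the first case adjacent layers are glued along $L_{K(n)}L_{K(n+1)}\bS$. Hopkins' chromatic splitting conjecture~\cite{Hov95} predicts the structure of this spectrum; see~\cite{BMR26} for recent progress in this \emph{coheight one} case. In the second case adjacent layers are glued along $L_{T(n)}L_{T(n+1)}\bS$.

Burklund, Hahn, Levy and Schlank~\cite{BHLS23} proved that the two kinds of layers differ at every height at least two. This leaves open whether the gluing terms differ. The fiber of $L_{T(n+1)}\bS\to L_{K(n+1)}\bS$ is non-zero and $K(n+1)$-acyclic, but it could have been $T(n)$-acyclic as well. We show that it never is.

\begin{thmx}[Corollaries~\ref{cor:gluing}, \ref{cor:telescope} and \ref{cor:splitting}]\label{thm:A}
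Let $p$ be a prime and let $n\ge 1$.
\begin{enumerate}
\item (Gluing) The map $L_{T(n)}L_{T(n+1)}\bS\to L_{K(n)}L_{K(n+1)}\bS$ is not an equivalence.
\item (Telescope) If $n\ge 2$, then $L_{T(n)}L_{T(n+1)}\bS$ is not $K(n)$-local.
\item (Splitting) The $K(1)_*$-vector space $K(1)_*L_{T(2)}\bS$ is infinite-dimensional.
\end{enumerate}
\end{thmx}

\begin{remark}
The spectrum $L_{K(1)}L_{K(2)}\bS$ is a finite sum of $K(1)$-local spheres and Moore spectra by~\cite{SY95}, \cite{GHM14} and~\cite{BGH22}, for $p\ge 5$, $p=3$ and $p=2$ respectively. Part~(3) shows that no description of this kind exists for the $T(2)$-local sphere, although the telescope conjecture is true at height one.
\end{remark}

We deduce Theorem~\ref{thm:A} from a statement about explicit classes. Let $\Gamma\cong\bZ_p$ be the quotient of $\bZ_p^\times$ by its torsion subgroup. The cyclotomic extensions of~\cite{CSY24} attach to each continuous character $\chi$ of $\Gamma$ a line bundle on the $T(m)$-local sphere. The circle transfer of this line bundle is a class $\gamma^{(m)}(\chi)\in\pi_1L_{T(m)}\bS$. After $K(m)$-localization, all of these classes become equal to $\eta$.

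\begin{thmx}[Theorem~\ref{thm:detection}]\label{thm:B}
Let $n\ge 1$, let $F$ be a generalized Moore spectrum of type $n$, and let $m\in\{n,n+1\}$ with $m\ge 2$. The classes $\gamma^{(m)}(\chi)$ have infinitely many distinct images in
\[
\pi_1\bigl(F\otimes L_{T(n)}L_{T(n+1)}\bS\bigr)\,.
\]
\end{thmx}

We detect these classes in $\TC(\BP{n}^{h\bZ})$, where $\bZ$ acts by Adams operations. By the asymptotic constancy theorem of~\cite{BHLS23}, this action becomes invisible on a small subgroup of $\bZ$, modulo a fixed finite complex of type $n+2$. The difficulty is that a class in the gluing term is non-zero only if it survives multiplication by \emph{every} power of $v_n$, and no fixed complex of type $n+2$ can certify this. We therefore argue by contradiction. A relation in the gluing term produces a class in the connective spectrum $F\otimes\TC(\BP{n}^{h\bZ})$, in a degree that does not depend on the relation. Such classes have a limit in $F\otimes \TR(\BP{n})$. The limit is then ruled out by the following algebraic theorem, in which $I_n=(p,v_1,\dots,v_{n-1})$.

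\begin{thmx}[Theorem~\ref{thm:torsion-free}]\label{thm:C}
Let $n\ge 1$ and $K\ge 1$. The Adams weight one part of the mod $(I_n,v_n^K)$ motivic cohomology of $\TR(\BP{n})$ has no $v_{n+1}$-power torsion.
\end{thmx}

\begin{remark}
The closest earlier work is~\cite{BHLS23}. We take from it the test rings, their boundedness, and the view of $\THH(\BP{n}^{h\bZ})$ as a family over $\bZ_p$; see also~\cite{LL23}. The results on the sphere proved or announced in~\cite{BHLS23} concern a single height. So does the recent theorem of Devalapurkar, Hahn, Lee and Yuan~\cite{DHLY26} that $L_{T(2)}\K(L_{K(1)}\bS)$ is descendable. The proof of Theorem~\ref{thm:C} uses the motivic filtration of~\cite{HRW22} and the computations for $\BP{n}$ in~\cite{HW22} and~\cite{AK26}.
\end{remark}

\begin{remark}
We only treat adjacent heights. For $n\ge 2$, we do not decide whether the map in Theorem~\ref{thm:A}(1) is a $K(n)$-equivalence, nor whether the unit $L_{T(n)}\bS\to L_{T(n)}L_{T(n+1)}\bS$ has a retraction.
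\end{remark}

\section{Truncated Brown--Peterson spectra}

We fix conventions in Section~\ref{sec:moore}. We then recall the Adams operations on $\BP{n}$ in Section~\ref{sec:adams}.

\subsection{Finite complexes}\label{sec:moore}

\begin{convention}
All spectra are $p$-completed. We write $\bT$ for the circle group and $L$ for its standard character. A \emph{generalized Moore spectrum} of type $m\ge 1$ is a finite spectrum $U$, built from the sphere by taking iterated cofibers of self maps, with
\[
\MU_*U=\MU_*/J\,,\qquad J=(p^{a_0},v_1^{a_1},\dots,v_{m-1}^{a_{m-1}})\,.
\]
Its $v_m$-self maps are always chosen to induce multiplication by a power of $v_m$. Such spectra and self maps exist by~\cite{HS98} and~\cite[\S~4]{HS99}. Classes in $\pi_*X$ are regarded as classes in $\pi_*(U\otimes X)$ through the bottom cell.
\end{convention}

We use the standard fracture square: if $F$ has type $n$, then
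\begin{equation}\label{eq:fracture}
F\otimes L_{n+1}^fX\simeq \bigl(F\otimes L_{T(n)}X\bigr)\times_{F\otimes L_{T(n)}L_{T(n+1)}X}\bigl(F\otimes L_{T(n+1)}X\bigr)\,.
\end{equation}

\begin{lem}\label{lem:range}
Let $m\ge 1$. Let $\{X_\alpha\}$ be a family of spectra such that the $W\otimes X_\alpha$ are uniformly bounded above for each finite $W$ of type $m+1$.
\begin{enumerate}
\item If $U$ is finite of type $m$, then the fibers of $U\otimes X_\alpha\to U\otimes L_{T(m)}X_\alpha$ are uniformly bounded above.
\item If $U$ is finite of type $m-1\ge 1$, then the fibers of $U\otimes X_\alpha\to U\otimes L_m^fX_\alpha$ are uniformly bounded above.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be a $v_m$-self map of $U$. It acts bijectively on $\pi_*(U\otimes X_\alpha)$ above a bound determined by $U/v$. This proves (1).

For (2), let $w$ be a $v_{m-1}$-self map of $U$. The fiber in question is the colimit over $K$ of the analogous fibers for $\Sigma^{-K|w|-1}U/w^K$. Each of these complexes is built from negative suspensions of $U/w$. So it suffices to apply (1) to $U/w$.
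\end{proof}

\subsection{Adams operations}\label{sec:adams}

For $n\ge 0$, we write $\BP{n}$ for the $\bE_3$ $\MU$-algebra form constructed by Hahn and Wilson. Their construction is inductive, and it provides $\MU$-algebra maps $\BP{n}\to\BP{n-1}$ \cite[\S~2]{HW22}.

\begin{rec}\label{rec:BHLS}
We need the following results.
\begin{enumerate}
\item The group $\bZ$ acts on the $\bE_\infty$-ring $\MU_{(p)}$ by an Adams operation $\Psi^\ell$, where $\ell>1$ is an integer prime to $p$. For $n\ge 1$, the spectrum $\BP{n}$ lifts to an $\bE_1\otimes\mathbb{A}_2$-algebra in $\bZ$-equivariant $\MU_{(p)}$-modules, and the action is locally unipotent~\cite[\S~5]{BHLS23}. We give $\BP{0}$ the trivial action.
\item For $n\ge 1$, after restricting to $p^k\bZ$ for some $k$, there is an equivariant equivalence of $\bE_1$-rings
\[
L_{T(n)}\BP{n}\simeq E_n^{h\mu_{p^n-1}\rtimes\widehat{\bZ}}\,.
\]
Here $E_n$ is Lubin--Tate theory over $\overline{\bF}_p$, the group $\widehat{\bZ}$ is the Galois group of $\bF_p$, and $\Psi^\ell$ acts through the center of the Morava stabilizer group~\cite[\S~5]{BHLS23}.
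\item Let $W$ be finite of type $n+2$. For $k\gg 0$, the cyclotomic spectrum $W\otimes\THH(\BP{n}^{hp^k\bZ})$ has bounded $\TR$, and it is equivalent to $W\otimes\THH(\BP{n}^{B\bZ})$ \cite[Theorem~C]{BHLS23}.
\item (Segal conjecture) If $U$ is finite of type $n+1$, then the Frobenius
\[
U\otimes\THH(\BP{n})\to U\otimes\THH(\BP{n})^{tC_p}
\]
has bounded above fiber~\cite[\S~4]{HW22}.
\item The ring $\pi_*\THH(\BP{n}/\MU)$ is polynomial over $\pi_*\BP{n}$ on generators of even degree. One generator is $\sigma^2v_{n+1}$, and $v_{n+1}$ is detected by $t\sigma^2v_{n+1}$ in the $\bT$-homotopy fixed points~\cite[\S\S~2, 5]{HW22}.
\end{enumerate}
\end{rec}

\begin{lem}\label{lem:equivariant}
For $n\ge 1$, there is a $\bZ$-equivariant map of $\bE_1$ $\MU$-algebras $\BP{n}\to\BP{n-1}$.
\end{lem}

\begin{proof}
Write $R=\BP{n}$ and $R'=\BP{n-1}$, before $p$-completion. The group $\bZ$ acts on the non-empty space of $\bE_1$ $\MU_{(p)}$-algebra maps $R\to R'$. Any action of $\bZ$ on a connected space has a homotopy fixed point, so it suffices to prove that this space is connected.

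We climb the Postnikov tower of $R'$. The space of maps to $\pi_0R'$ is contractible. For $k>0$, the fibers of the $k$-th stage over the previous one are empty or have set of components $\THH^{k+1}(R/\MU;\pi_kR')$. This group is zero for odd $k$, because $R'$ is even. It is zero for even $k$, because $\THH_*(R/\MU;\bZ_{(p)})$ is free and even by Recollection~\ref{rec:BHLS}(5). Hence every stage of the tower of mapping spaces is connected, and the transition maps are surjective on $\pi_1$. The limit is therefore connected.
\end{proof}

\begin{convention}\label{conv:level}
At most two values of $n$ are in play at a time. We replace $\bZ$ once and for all by a subgroup $p^k\bZ$, chosen so small that Recollection~\ref{rec:BHLS}(2) holds, and that (3) holds for one $W$ and all further subgroups $p^j\bZ$. For $R=\BP{n}$ and $j\ge 0$, we put
\[
R_j=R^{hp^j\bZ}\,,\qquad G_j=\bZ/p^j\,,\qquad \Phi_j(R)=\TC(R_j)^{hG_j}\,.
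\]
There are maps $\TC(R_0)=\Phi_0(R)\to\Phi_j(R)$. By the thick subcategory theorem, the spectra $W\otimes\TC(R_j)$ are uniformly bounded above in $j$ for every finite $W$ of type $n+2$. The same then holds for $W\otimes\Phi_j(R)$. So Lemma~\ref{lem:range} applies to both families with $m=n+1$. In particular,
\[
L_{T(n+1)}\Phi_j(R)\simeq \bigl(L_{T(n+1)}\TC(R_j)\bigr)^{hG_j}\,.
\]
\end{convention}

\section{Cyclotomic extensions}

We now construct the classes in Theorem~\ref{thm:B} and find their images in $\Phi_j(R)$.

\begin{defin}\label{def:gamma}
The spectrum $(\Sigma^\infty_+\bT)^{h\bT}$ is equivalent to $\Sigma\bS$. Let $\gamma\in\pi_1\bS^{B\bT}$ be the image of its generator under the collapse map $\bT_+\to S^0$. For a complex line bundle $\xi$ on a space $Z$, let $\gamma(\xi)\in\pi_1\bS^Z$ be the pullback of $\gamma$. It depends only on the isomorphism class of $\xi$, and it equals $\eta$ when $\xi$ is trivial.

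If a group $G$ acts on a spectrum $X$ with an equivariant unit $\bS\to X$, and $\chi$ is a character of $G$, then we also write $\gamma(\chi)$ for the resulting class in $\pi_1X^{hG}$.
\end{defin}

\begin{rec}\label{rec:cyclotomic}
Let $m\ge 1$. Carmeli, Schlank and Yanovski~\cite{CSY24} construct $(\bZ/p^i)^\times$-Galois extensions $L_{T(m)}\bS[\omega^{(m)}_{p^i}]$ of $L_{T(m)}\bS$. Taking fixed points for the torsion subgroup of $\bZ_p^\times$ gives a tower of $\Gamma/p^i$-Galois extensions $\Omega_i^{(m)}$. The $K(m)$-localization of this tower is classified by a character of the extended Morava stabilizer group. On the small stabilizer group, this character is the reduced norm up to inversion.

Let $m\ge 2$ and let $A$ be a $T(m-1)$-local ring. Cyclotomic redshift~\cite{BCSY25} gives natural equivariant equivalences
\[
L_{T(m)}\K\bigl(A[\omega_{p^i}^{(m-1)}]\bigr)\simeq L_{T(m)}\K(A)[\omega_{p^i}^{(m)}]\,.
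\]
The extension of level $p^{i+1}$ is obtained from $\Omega_i$ by adjoining $\omega_p$; when $p=2$, read $2^{i+2}$ and $\omega_4$. We apply cyclotomic redshift to $A=L_{T(m-1)}\bS$ and to $A=\Omega_i^{(m-1)}$, and take fixed points for the torsion subgroup. This gives a $\Gamma/p^i$-equivariant unital map
\begin{equation}\label{eq:redshift}
\Omega_i^{(m)}\longrightarrow L_{T(m)}\K(\Omega_i^{(m-1)})\,.
\end{equation}
\end{rec}

\begin{defin}
For a character $\chi$ of $\Gamma/p^i$, we write $\gamma^{(m)}(\chi)$ for the class $\gamma(\chi)$ in
\[
\pi_1(\Omega_i^{(m)})^{h\Gamma/p^i}=\pi_1L_{T(m)}\bS\,.
\]
It is unchanged by increasing $i$.
\end{defin}

\begin{lem}\label{lem:Kn}
The image of $\gamma^{(m)}(\chi)$ in $\pi_1L_{K(m)}\bS$ is $\eta$.
\end{lem}

\begin{proof}
Let $\bZ$ act on the tower through a topological generator of $\Gamma$. By~\cite{DH04}, we have $L_{K(m)}\bS\simeq(L_{K(m)}\operatorname{colim}_i\Omega_i^{(m)})^{h\bZ}$. So the image in question is $\gamma(\chi|_{\bZ})$. Every line bundle on $B\bZ$ is trivial.
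\end{proof}

\begin{prop}\label{prop:image}
Let $m\ge 2$ and $R=\BP{m-1}$. There is a non-zero homomorphism $\theta\colon\bZ\to\Gamma$ with the following property. If $\chi$ is a character of $\Gamma$ such that $\chi\theta$ factors through $G_j$, then the unit map $L_{T(m)}\bS\to L_{T(m)}\Phi_j(R)$ sends $\gamma^{(m)}(\chi)$ to $\gamma(\chi\theta)$.
\end{prop}

\begin{proof}
Write $E=E_{m-1}$ and $\mu=\mu_{p^{m-1}-1}$. Let $\mathbb{G}\to\Gamma$ be the character that classifies the tower $L_{K(m-1)}\Omega_i^{(m-1)}$, and let $\theta$ be its restriction along our action of $\bZ$. Then $\theta\ne 0$, because the reduced norm of a positive power of $\ell$ has infinite order. The character is trivial on the finite group $\mu$.

Choose $i$ so that $\chi$ is a faithful character of $\Gamma/p^i$. Let $\bS_W$ denote the spherical Witt vectors of $\overline{\bF}_p$. By Recollection~\ref{rec:BHLS}(2), we obtain a map of $\bE_1$-rings
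\[
\Omega_i^{(m-1)}\longrightarrow E^{h\mu}\simeq L_{T(m-1)}(R\otimes\bS_W)\,.
\]
It is equivariant for $\bZ\times\bZ$. The first factor acts on $R$, and the second acts on $\bS_W$ by Frobenius. The subgroup $p^j\bZ$ of the first factor maps trivially to $\Gamma/p^i$. So the map lifts to a $(G_j\times\bZ)$-equivariant map with target $L_{T(m-1)}(R_j\otimes\bS_W)$.

The ring $R_j\otimes\bS_W$ is $T(m)$-acyclic. By purity~\cite{LMMT24}, its $T(m)$-local K-theory is therefore unchanged by $T(m-1)$-localization. Using~\eqref{eq:redshift} and the cyclotomic trace, we get a $(G_j\times\bZ)$-equivariant unital map
\[
\Omega_i^{(m)}\longrightarrow L_{T(m)}\TC(R_j\otimes\bS_W)\,.
\]
Now $\THH(\bS_W)\simeq\bS_W$ and $\bS_W^{h\bZ}\simeq\bS$. So the fixed points of the target are $L_{T(m)}\Phi_j(R)$. The induced map from $L_{T(m)}\bS$ preserves $1$, so it is the unit map. It sends $\gamma^{(m)}(\chi)$ to the value of $\gamma$ on the pullback of $\chi$ to $BG_j\times B\bZ$. Line bundles on $B\bZ$ are trivial, so this pullback is isomorphic to the pullback of $\chi\theta$ from $BG_j$.
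\end{proof}

\section{Topological restriction homology}\label{sec:TR}

In this section $R=\BP{n}$ with $n\ge 0$, and $q=p^{n+1}$. The Adams operations play no role. We first describe a complex computing the motivic cohomology of $\TR(R)$. We then prove Theorem~\ref{thm:C} and translate it into a statement about homotopy classes.

For a bounded below cyclotomic spectrum $Y$ we use the formula of~\cite[\S~II.4]{NS18}:
\[
\TR(Y)=\operatorname{fib}\Bigl(\prod_{l\ge 0}Y^{hC_{p^l}}\longrightarrow\prod_{l\ge 0}Y^{tC_{p^{l+1}}}\Bigr)\,,\qquad (x_l)\longmapsto(\can\,x_{l+1}-\varphi x_l)\,.
\]
We call $x_l$ the \emph{$l$-th component}. Keeping only the components with $l\le N$ defines $\TR^{N+1}(Y)$. This spectrum has a finite filtration with quotients $Y_{hC_{p^l}}$ for $0\le l\le N$, and $\TR=\lim\TR^{N+1}$.

\subsection{The motivic complex}

\begin{rec}\label{rec:motivic}
Hahn, Raksit and Wilson~\cite{HRW22} construct an evenly faithfully flat map of connective cyclotomic $\bE_\infty$-rings $\THH(\MU)\to\THH(\MU/\mathrm{MW})$, whose target is even. Let $Y^\bullet$ be the base change of its cobar construction to $\THH(R)$. This is a cosimplicial cyclotomic $\bE_2$-ring whose terms are connective and even, with $\pi_0=\bZ_p$. Put
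\[
B^\bullet=\pi_*(Y^\bullet)^{h\bT}\,,\qquad P^\bullet=\pi_*(Y^\bullet)^{t\bT}=B^\bullet[t^{-1}]\,.
\]
Here $t$ is the Euler class of $L$ for some orientation. The ring $B^k$ is $t$-adically complete, with associated graded $\pi_*Y^k[t]$. We write $H^s(-)_d$ for cosimplicial cohomology in cohomological degree (that is, Adams weight) $s$ and internal degree $d$.

The cover $\THH(\MU)\to\MU$ is also evenly faithfully flat, and the two covers compute the same motivic cohomology~\cite[Appendix~A]{HRW22}. We therefore have the following facts.
\begin{enumerate}
\item We have $v_{n+1}\equiv t\mu$ modulo $(I_{n+1},t^2)$ for a class $\mu$ of degree $2q$, and the sequence $(p,v_1,\dots,v_n,\mu)$ is regular on each $\pi_*Y^k$. This follows from Recollection~\ref{rec:BHLS}(5), since both maps
\[
\THH(R/\MU)\longrightarrow \THH(R/\MU)\otimes_{\THH(R)}Y^k\longleftarrow Y^k
\]
are $p$-completely faithfully flat on homotopy groups.
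\item We have
\[
H^*(\pi_*Y^\bullet/I_{n+1})=\bF_p\langle\lambda_1,\dots,\lambda_{n+1}\rangle[\mu]\,,
\]
where the exterior generator $\lambda_i$ lies in $H^1$ in internal degree $2p^i$. On this cohomology, the Frobenius $Y^\bullet\to(Y^\bullet)^{tC_p}$ induces the localization that inverts $\mu$ \cite[\S\S~2--3]{AK26}. Our class $\mu$ is written $\mu^{p^{n+1}}$ there.
\item In the $t$-adic spectral sequence for $H^*(P^\bullet/I_{n+2})$, there is a non-zero differential from $t^{-1}$ to a unit multiple of $t^{p-1}\lambda_1$ \cite[\S~4]{AK26}.
\end{enumerate}
\end{rec}

Let $e_l=[p^l](t)$ be the Euler class of $L^{p^l}$. Changing the orientation multiplies $e_l$ by an element of $1+(e_l)$. So the ideals $(e_l)$ are cosimplicial. By the Gysin sequence, $\varphi(e_l)$ generates the ideal $(e_{l+1})$ of $P^k$.

Below, $J$ denotes an invariant ideal $(p^{a_0},\dots,v_{m-1}^{a_{m-1}})$ with $m\in\{n,n+1\}$ and $m\ge 1$. It is regular on $B^k$ and $P^k$ by Recollection~\ref{rec:motivic}(1).

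\begin{lem}\label{lem:regular}
The element $e_l$ is a non-zero-divisor on $B^k/J$ and $P^k/J$. Hence, if $U$ is a generalized Moore spectrum with ideal $J$, then
\[
\pi_*\bigl(U\otimes(Y^k)^{hC_{p^l}}\bigr)=B^k/(J,e_l)\,,\qquad \pi_*\bigl(U\otimes(Y^k)^{tC_{p^{l+1}}}\bigr)=P^k/(J,e_{l+1})\,.
\]
\end{lem}

\begin{proof}
The module $\MU_*/J$ is a finite extension of shifts of $\MU_*/I_m$, so we may assume $J=I_m$. If $m=n$, then the leading term of $e_l$ is a monomial in $v_n$ and $t$, which is a non-zero-divisor.

If $m=n+1$, then $v=v_{n+1}$ is a non-zero-divisor, as its leading term is $t\mu$. It suffices to show that $e_l$ divides a power of $v$ in $B^k/I_{n+1}$. This is clear for $e_0=t$. If $e_l$ divides $v^N$, then $e_{l+1}$ divides $\varphi(v^N)=v^N$ in $P^k/I_{n+1}$. Since $t$ divides $v$, it follows that $e_{l+1}$ divides a larger power of $v$ in $B^k/I_{n+1}$.

The last assertion follows from the Gysin sequence.
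\end{proof}

\begin{defin}
Let $\cT(J)=\cT_R(J)$ be the total complex of
\[
\can-\varphi\colon\prod_{l\ge 0}B^\bullet/(J,e_l)\longrightarrow\prod_{l\ge 0}P^\bullet/(J,e_{l+1})\,,
\]
with the source starting in cohomological degree zero. We call $H^*\cT(J)$ the \emph{mod $J$ motivic cohomology of $\TR(R)$}.
\end{defin}

For $n\ge 1$, Lemma~\ref{lem:regular} gives short exact sequences
\begin{gather}
0\to\cT(I_n)\xrightarrow{v_n^K}\cT(I_n)\to\cT(I_n,v_n^K)\to 0\,,\label{eq:ses1}\\
0\to\cT(I_n,v_n^{K-1})\xrightarrow{v_n}\cT(I_n,v_n^K)\to\cT(I_{n+1})\to 0\,.\label{eq:ses2}
\end{gather}
A sufficiently large $p$-th power of $v_{n+1}$ acts on $\cT(I_n,v_n^K)$. So it makes sense to invert $v_{n+1}$ on this complex.

\subsection{Torsion-freeness}

The next two lemmas bound the cohomology of $\cT$ from below and from above.

\begin{lem}\label{lem:below}
If $p\in J$ and $d\le 0$, then $H^1(\cT(J))_d=0$.
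\end{lem}

\begin{proof}
Since $Y^k$ is connective, $B^k$ and $P^k$ agree in degrees at most zero. So for $l\ge 1$, the map $\can\colon B^k/(J,e_l)\to P^k/(J,e_l)$ is surjective in degree $d$. Its kernel is isomorphic to the degree $d+2$ part of $P^k/B^k$ modulo $J$. This kernel is zero for $d<0$ and is $\bF_p$ for $d=0$. The same description applies to $B^k/(J,e_0)=\pi_*Y^k/J$ in degree $d$.

We can therefore solve the equations $\can\,x_{l+1}-\varphi x_l=y_l$ recursively. So $\can-\varphi$ is surjective in degree $d$, and $\cT(J)_d$ is quasi-isomorphic to its kernel. The kernel is the limit of a tower of surjections. The layers of the tower are zero or are constant cosimplicial groups $\bF_p$. Thus each stage has finite $H^0$ and vanishing $H^1$, and so $H^1$ of the limit vanishes.
\end{proof}

\begin{lem}\label{lem:above}
Let $\cT/v$ be the cone of $v=v_{n+1}$ on $\cT(I_{n+1})$. Then $H^0(\cT/v)_d=0$ for $d\ge 2q$.
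\end{lem}

\begin{proof}
Write $\bar B=B^\bullet/I_{n+1}$ and $\bar P=P^\bullet/I_{n+1}$. Let $C_l$ and $D_l$ be the cones of $v$ on $\bar B/e_l$ and $\bar P/e_l$. There is an exact sequence
\[
\prod_lH^{-1}C_l\to\prod_lH^{-1}D_{l+1}\to H^0(\cT/v)\to\prod_lH^0C_l\to\prod_lH^0D_{l+1}\,,
\]
whose outer maps are $\can-\varphi$. Fix $d\ge 2q$. We show that in degree $d$, the map $\can$ is zero on $H^{-1}$ and $H^0$, while $\varphi$ is bijective on $H^{-1}$ and injective on $H^0$. This implies the lemma.

\emph{The canonical map.} Since $v$ is a non-zero-divisor, $C_l$ is quasi-isomorphic to the cone of $e_l\bar B/ve_l\bar B\to\bar B/v\bar B$, and similarly for $D_l$. Let $G$ be the image of $\bar B$ in $\bar P/v\bar P$. Let $G'$ be the image of $e_l\bar B$ in $e_l\bar P/ve_l\bar P$. Then $\can\colon C_l\to D_l$ factors through the cone of $G'\to G$.

The $t$-adic filtration on $G$ is complete. Its associated graded is $\pi_*Y^\bullet/(I_{n+1},\mu)[t]$, whose cohomology is $\bF_p\langle\lambda_1,\dots,\lambda_{n+1}\rangle[t]$ by Recollection~\ref{rec:motivic}(1) and (2). So $H^0G$ lies in internal degrees at most $0$, and $H^1G$ lies in internal degrees at most $2q$. The associated graded of $G'$ is the same, with internal degrees lowered by two. Hence $H^0G$, $H^0G'$ and $H^1G'$ all vanish in degree $d$. The cone of $G'\to G$ therefore has no $H^{-1}$ or $H^0$ in degree $d$.

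\emph{The Frobenius.} Let $Z$ and $Z'$ be the cones of $\varphi\colon\bar B\to\bar P$ and $\varphi\colon e_l\bar B\to e_{l+1}\bar P$. Filter the sources by powers of $t$ and the targets by powers of $\varphi(t)$. These filtrations are complete. Each graded piece of either map is
\[
\varphi\colon\pi_*Y^\bullet/I_{n+1}\longrightarrow\pi_*(Y^\bullet)^{tC_p}/I_{n+1}\,,
\]
with internal degrees lowered by a non-negative amount. By Recollection~\ref{rec:motivic}(2), the cone of this map has cohomology $\bF_p\langle\lambda_1,\dots,\lambda_{n+1}\rangle\otimes\mu^{-1}\bF_p[\mu^{-1}]$. It follows that $H^sZ$ and $H^sZ'$ vanish in positive internal degrees for $s\le 1$.

The cone of $\varphi\colon C_l\to D_{l+1}$ is the cone of $v$ acting on the cone of $Z'\to Z$. Its groups $H^{-2}$ and $H^{-1}$ in degree $d$ are thus built from groups $H^sZ$ and $H^sZ'$ with $s\le 1$, in degrees $d$ and $d-(2q-2)$. Both degrees are positive, so these groups vanish.
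\end{proof}

\begin{thm}\label{thm:torsion-free}
Let $K\ge 1$, with $K=1$ if $n=0$. Then $H^1\cT(I_n,v_n^K)$ has no $v_{n+1}$-power torsion.
\end{thm}

\begin{proof}
Here $v_0=p$. Write $\cT_K=\cT(I_n,v_n^K)$, and let $N_K$ be the cone of $\cT_K\to v_{n+1}^{-1}\cT_K$. We must show that the boundary map
\[
\partial\colon H^0(N_K)_d\longrightarrow H^1(\cT_K)_d
\]
is zero for every even $d$. For $d\le 0$, its target is zero by Lemma~\ref{lem:below}.

Let $d>0$. The complex $N_1$ has an exhaustive increasing filtration. Its $i$-th quotient, for $i\ge 1$, is $\cT/v$ with internal degrees lowered by $i(2q-2)$. Since $d+i(2q-2)\ge 2q$, Lemma~\ref{lem:above} gives $H^0(N_1)_d=0$. This settles the case $K=1$.

For $K>1$, the sequence~\eqref{eq:ses2} now shows that $v_n\colon H^0(N_{K-1})_{d-|v_n|}\to H^0(N_K)_d$ is surjective. This map commutes with $\partial$, and the result follows by induction on $K$.
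\end{proof}

\subsection{Homotopy classes}

\begin{construction}\label{con:e}
Let $U$ be a generalized Moore spectrum with ideal $J$. Apply $\tau_{\ge 2i}$ to each factor in the formula for $U\otimes\TR(Y^\bullet)$, and totalize. By Lemma~\ref{lem:regular}, this gives a filtration of $\operatorname{Tot}(U\otimes\TR(Y^\bullet))$ whose $i$-th graded piece has $\pi_{2i-s}=H^s(\cT(J))_{2i}$. The quotient by the $i$-th stage of the filtration is $(2i-2)$-truncated. So every class in degree $2i-1$ lifts uniquely to the $i$-th stage, and we obtain a homomorphism
\[
\varepsilon\colon\pi_{2i-1}(U\otimes\TR(R))\longrightarrow H^1(\cT(J))_{2i}\,.
\]
It is natural in $U$ and for $\bE_1$ $\MU$-algebra maps between the rings $R$. If $U$ has type $m$, we write $\bar\varepsilon$ for the composite of $\varepsilon$ with the map to $H^1\cT(I_m)$.
\end{construction}

\begin{prop}\label{prop:purity}
Let $n\ge 1$ and let $F$ be a generalized Moore spectrum of type $n$ with $v_n$-self map $w$. Let $d$ be odd and let $K|w|>d$. Suppose that the image of $z\in\pi_d(F\otimes\TR(R))$ in $\pi_d(F/w^K\otimes\TR(R))$ is killed by a $v_{n+1}$-self map. Then $\bar\varepsilon(z)=0$.
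\end{prop}

\begin{proof}
Say that $w$ induces $v_n^c$. The image of $\bar\varepsilon(z)$ in $H^1\cT(I_n,v_n^{cK})$ is $v_{n+1}$-power torsion, so it is zero by Theorem~\ref{thm:torsion-free}. By~\eqref{eq:ses1}, the class $\bar\varepsilon(z)$ lies in the image of $H^1(\cT(I_n))_{d+1-K|w|}$. This group is zero by Lemma~\ref{lem:below}.
\end{proof}

We next produce classes on which $\bar\varepsilon$ does not vanish. They are modeled on the elements $dV^r(1)$ of the de Rham--Witt complex~\cite{Hes96}.

\begin{defin}\label{def:delta}
For $r\ge 1$, choose $\delta_r\in\pi_1\TR(\bS)$ whose $l$-th component is zero for $l<r$, and is $\gamma(L^{p^{l-r}}|_{C_{p^l}})$ for $l\ge r$.

Such a class exists because these components are compatible. Indeed, $\gamma(L|_{C_{p^r}})$ factors through the fixed points of the finite free $C_{p^r}$-spectrum $\Sigma^\infty_+\bT$, so $\can$ kills it. Moreover, the Frobenius of $\bS$ is inflation along $C_{p^{l+1}}\to C_{p^l}$ followed by $\can$.
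\end{defin}

\begin{prop}\label{prop:nonzero}
Let $U$ be a generalized Moore spectrum of type $n+1$ with $v_{n+1}$-self map $v$. There is an $r\in\{1,2\}$ such that $\bar\varepsilon(v^b(\delta_r-\eta))\ne 0$ in $H^1\cT_R(I_{n+1})$ for all $b\ge 0$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:torsion-free} with $K=1$, we may take $b=0$. It then suffices to show that $\bar\varepsilon(\delta_1-\delta_2)\ne 0$. The component of $\delta_1-\delta_2$ at $l=1$ is $\gamma(L|_{C_p})$.

Write $\bar B=B^\bullet/I_{n+1}$. The cofiber sequence $S^0\to S^L\to\Sigma\bT_+$ induces the short exact sequence
\[
0\to\bar B\to t^{-1}\bar B\to t^{-1}\bar B/\bar B\to 0\,.
\]
By Definition~\ref{def:gamma} and the geometric boundary theorem, $\gamma$ is represented in $H^1\bar B$ by $\pm\partial(t^{-1})$. So $\bar\varepsilon(\delta_1-\delta_2)$ projects to $\pm\partial(t^{-1})\in H^1(\bar B/e_1)$.

Now $t^p$ divides $e_1$ modulo $p$. If this projection were zero, then $t^{-1}$ would lift to an element of $H^0(t^{-1}\bar B/t^p\bar B)$. This contradicts Recollection~\ref{rec:motivic}(3).
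\end{proof}

\section{Hochschild homology of fixed points}

Again let $R=\BP{n}$ with $n\ge 0$. In this section we form the limit, in $\TR(R)$, of a sequence of classes in $\TC(R_0)$. Throughout, $U$ is a finite spectrum of positive type.

\subsection{A family over the $p$-adic integers}

\begin{rec}\label{rec:W}
Let $\bW=\THH(\bS^{B\bZ})$. The following facts are from~\cite[\S~3 and Appendix~A]{BHLS23}.
\begin{enumerate}
\item Non-equivariantly, $\bW\simeq C^0(\bZ_p;\bS)\otimes\bS^{B\bZ}$. So each clopen subset $O\subset\bZ_p$ gives an idempotent $1_O$. These satisfy $\varphi(1_O)=\can(1_{pO})$.
\item The stalk of $\bW$ at an integer $a$ is the ring of cochains on the space of degree $a$ loops in $B\bZ$. This space is $\bR/\bZ$, with $\bT$ rotating at speed $a$.
\item Local unipotence gives $R_0\otimes_{\bS^{B\bZ}}\bS\simeq R$. Hence $R_j\simeq R_0\otimes_{\bS^{B\bZ}}\bS^{B(p^j\bZ)}$.
\end{enumerate}
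We write $X_a$ for the stalk of the $\bW$-module $\THH(R_0)$ at $a\in\bZ_p$. The map $\THH(R_0)\to\THH(R)$ factors through $X_0$. We will also use that $M\simeq(M\otimes_{\bS^{B\bZ}}\bS)^{h\bZ}$ for every $\bS^{B\bZ}$-module $M$. This holds because $(-)^{h\bZ}$ is a finite limit.
\end{rec}

Let $\cC$ be the ring of locally constant functions $\bZ_p\to\bZ$. It is coherent. A finitely presented $\cC$-module is a locally constant sheaf on $\bZ_p$, because the entries of a presentation matrix are locally constant. In particular, a section that vanishes at a sequence of points converging to $0$ vanishes near $0$.

\begin{lem}\label{lem:fp}
Each group $\pi_d(U\otimes\THH(R_0))$ is a finitely presented $\cC$-module with finite stalks, and it vanishes for $d\ll 0$.
\end{lem}

\begin{proof}
Put $\mathbb{V}=\bW\otimes_{\bS^{B\bZ}}\bS\simeq C^0(\bZ_p;\bS)$. As $\THH(R_0)\simeq(\THH(R_0)\otimes_{\bW}\mathbb{V})^{h\bZ}$, it suffices to treat $\THH(R_0)\otimes_{\bW}\mathbb{V}$.

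Base change the cyclic bar construction. Its term in degree $k$ becomes the tensor product over $\mathbb{V}$ of $k+1$ modules $R_0\otimes_{\bS^{B\bZ}}\mathbb{V}$. These are formed along the maps $\bS^{B\bZ}\to\bW\to\mathbb{V}$ given by $k+1$ points of the circle. The circle is connected, so each of these maps is homotopic to the one that factors through $\bS$. The term in degree $k$ is therefore equivalent to $R^{\otimes k+1}\otimes\mathbb{V}$.

After tensoring with $U$, its homotopy groups are $\pi_*(U\otimes R^{\otimes k+1})\otimes\cC$. The first factor is finite in each degree and is bounded below uniformly in $k$. The skeletal spectral sequence finishes the proof.
\end{proof}

\begin{construction}\label{con:limit}
Fix an integer $r\ge 1$ and a non-principal ultrafilter on an infinite set of integers $j\ge r$. Given classes $y_j\in\pi_d(U\otimes\TC(R_0))$ for $j$ in this set, we define
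\[
\lim y_j\in\pi_d(U\otimes\TR(R))\,.
\]

For a clopen subset $O$, the elements $(1_{p^lO})_{0\le l\le N}$ form an idempotent of $\TR^{N+1}(\bW)$, by Recollection~\ref{rec:W}(1). Let $M_N$ be the summand of $\pi_d(U\otimes\TR^{N+1}(R_0))$ cut out by the idempotent for $O=\bZ_p$. It is a $\cC$-module. By Lemma~\ref{lem:fp} and the filtration of $\TR^{N+1}$ by homotopy orbits, $M_N$ is finitely presented with finite stalks.

Near $0$, the sheaf $M_N$ is thus constant with finite value. So there is a section $y^N\in M_N$ that agrees with the image of $y_j$ at the point $p^{j-r}$, for almost all $j$ with respect to the ultrafilter. The germ of $y^N$ at $0$ is unique. It determines a class in $\pi_d(U\otimes\TR^{N+1}(R))$. These classes are compatible as $N$ varies. As the groups containing them are finite, they define $\lim y_j$.

By uniqueness of the germ, $\lim$ is additive, natural in $U$, and natural for $\bZ$-equivariant maps of the rings $R$.
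\end{construction}

\subsection{The limit of the transfer classes}

Let $\chi_j$ be the character $c\mapsto\exp(-2\pi ic/p^j)$ of $\bZ$. For $j\ge j_0$, both $\chi_j$ and $\chi_{j_0}$ are characters of $G_j$.

\begin{prop}\label{prop:limit}
Let $U$ have type $n+1$. There is a bound $d_0$, depending only on $U$ and $R$, with the following property. Let $d>d_0$, let $u\in\pi_{d-1}U$, and fix $j_0$. Suppose that for each $j\ge j_0$ in the index set, the class $y_j\in\pi_d(U\otimes\TC(R_0))$ maps to
\[
u\cdot\bigl(\gamma(\chi_j)-\gamma(\chi_{j_0})\bigr)\in\pi_d(U\otimes\Phi_j(R))\,.
\]
Then $\lim y_j=u\cdot(\delta_r-\eta)$.
\end{prop}

\begin{proof}
\emph{Step 1: the stalk at $a\in p^j\bZ$.} The space of degree $a$ loops in $B(p^j\bZ)$ is $\bR/p^j\bZ$. The group $G_j$ acts on it by translation, and $s\in\bR/\bZ=\bT$ acts by translation by $as$. By Recollection~\ref{rec:W}(2) and (3), there is a $(G_j\times\bT)$-equivariant map
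\[
\THH(R_j)\simeq\THH(R_0)\otimes_{\bW}\THH(\bS^{B(p^j\bZ)})\longrightarrow X_a\otimes_{\bS^{\bR/\bZ}}\bS^{\bR/p^j\bZ}\,.
\]
The target is $(X_a\otimes_{\bS^{\bR/\bZ}}\bS)^{hp^j\bZ}$, so its $G_j$-fixed points are $X_a$. Hence the map $\TC(R_0)\to X_a^{h\bT}$ factors through $\Phi_j(R)$.

The resulting composite $\bS^{BG_j}\to\Phi_j(R)\to X_a^{h\bT}$ factors through the cochains on the Borel construction $(\bR/p^j\bZ)_{h(G_j\times\bT)}$. The action on $\bR/p^j\bZ$ is transitive, with stabilizer $\{(c,s):c+as\equiv 0\bmod p^j\}$. The characters $\chi_j$ and $L^{a/p^j}$ agree on this stabilizer, so they define isomorphic line bundles on the Borel construction. It follows that $y_j$ maps to
\[
u\cdot\bigl(\gamma(L^{a/p^j})-\gamma(L^{a/p^{j_0}})\bigr)\in\pi_d(U\otimes X_a^{h\bT})\,.
\]

\emph{Step 2: the components with $l\ge r$.} Take $N\ge l\ge r$. The $l$-th component of the stalk of $M_N$ at $p^{j-r}$ lies in $\pi_d(U\otimes X_a^{hC_{p^l}})$, where $a=p^{j-r+l}$. Once $j\ge j_0+r$, the character $L^{a/p^{j_0}}$ is trivial on $C_{p^l}$. So, by Step 1, the $l$-th component of $y_j$ at this point is
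\[
x_l=u\cdot\bigl(\gamma(L^{p^{l-r}}|_{C_{p^l}})-\eta\bigr)\,.
\]
This class comes from $U\otimes\bS^{BC_{p^l}}$ and does not depend on $j$.

Now replace $(-)^{hC_{p^l}}$ by the limit over a finite skeleton of $BC_{p^l}$. Applied to $U\otimes\THH(R_0)$, this functor yields finitely presented $\cC$-modules, by Lemma~\ref{lem:fp}. The difference between $x_l$ and the $l$-th component of $y^N$ vanishes at a sequence of points converging to $0$. So it vanishes at $0$.

This holds for every skeleton, and the homotopy groups of $U\otimes\THH(R)$ are finite. Hence $\lim y_j$ has $l$-th component $x_l$. This is also the $l$-th component of $u\cdot(\delta_r-\eta)$.

\emph{Step 3: conclusion.} The fiber of $U\otimes\TR^{l+1}(R)\to U\otimes\THH(R)^{hC_{p^l}}$ is a finite extension of homotopy fixed points of the fiber of the Frobenius. By Recollection~\ref{rec:BHLS}(4), it is $d_0$-truncated for some $d_0$ independent of $l$. So for $d>d_0$, a class in $\pi_d(U\otimes\TR(R))$ is determined by its components with $l\ge r$.
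\end{proof}

\section{The telescopic sphere}

We first prove Theorem~\ref{thm:B} and then derive the three parts of Theorem~\ref{thm:A}.

\subsection{Detection}

\begin{thm}\label{thm:detection}
Let $n\ge 1$, let $F$ be a generalized Moore spectrum of type $n$, and let $m\in\{n,n+1\}$ with $m\ge 2$. The classes $\gamma^{(m)}(\chi)$ have infinitely many distinct images in $\pi_1(F\otimes L_{T(n)}L_{T(n+1)}\bS)$.
\end{thm}

\begin{proof}
Write $R=\BP{n}$ and $R'=\BP{n-1}$, and fix the map $R\to R'$ of Lemma~\ref{lem:equivariant}. Let $\theta$ be the homomorphism of Proposition~\ref{prop:image} for $\BP{m-1}$. Since $\theta\ne 0$, we can choose characters $\tilde\chi_j$ of $\Gamma$ with $\tilde\chi_j\theta=\chi_j$.

Suppose that the theorem is false. Then there are an index $j_0$ and an infinite set of $j\ge j_0$ for which
\[
g_j=\gamma^{(m)}(\tilde\chi_j)-\gamma^{(m)}(\tilde\chi_{j_0})
\]
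maps to zero in $\pi_1(F\otimes L_{T(n)}L_{T(n+1)}\bS)$.

\emph{Choice of constants.} Let $w$ be a $v_n$-self map of $F$. Let $r\in\{1,2\}$ be given by Proposition~\ref{prop:nonzero} for $R'$ and $F$. Using Lemma~\ref{lem:range} and Convention~\ref{conv:level}, choose $b$ so large that $d=b|w|+1$ satisfies:
\begin{enumerate}
\item[(a)] $\pi_d(F\otimes\TC(R_0))\to\pi_d(F\otimes L_{n+1}^f\TC(R_0))$ is bijective;
\item[(b)] $\pi_d(F\otimes\Phi_j(R'))\to\pi_d(F\otimes L_{T(n)}\Phi_j(R'))$ is injective for all $j\ge 0$;
\item[(c)] $d$ exceeds the bound of Proposition~\ref{prop:limit} for $F$ and $R'$.
\end{enumerate}
Next choose $K$ with $K|w|>d$, and put $V=F/w^K$. Finally, choose a $v_{n+1}$-self map $v$ of $V$ of such large degree that $d'=d+|v|$ satisfies:
\begin{enumerate}
\item[(d)] $\pi_{d'}(V\otimes\Phi_j(R))\to\pi_{d'}(V\otimes L_{T(n+1)}\Phi_j(R))$ is injective for all $j\ge 0$;
\item[(e)] $d'$ exceeds the bound of Proposition~\ref{prop:limit} for $V$ and $R$.
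\end{enumerate}
None of these choices depends on $j$.

\emph{Gluing.} The class $w^bg_j$ vanishes in the lower corner of the fracture square~\eqref{eq:fracture}. By (a), there is therefore a class
\[
y_j\in\pi_d(F\otimes\TC(R_0))
\]
whose $T(m)$-localization is the image of $w^bg_j$ under the unit, and whose localization at the other height in $\{n,n+1\}$ is zero. Let $y=\lim y_j\in\pi_d(F\otimes\TR(R))$, as in Construction~\ref{con:limit}. We claim that there is a class $z\in\pi_d(F\otimes\TR(R))$ such that
\begin{equation}\label{eq:z}
vz=0\ \text{ in }\pi_{d'}(V\otimes\TR(R))\,,\qquad z\mapsto w^b(\delta_r-\eta)\ \text{ in }\pi_d(F\otimes\TR(R'))\,.
\end{equation}

\emph{The case $m=n$.} Here $y_j$ is $T(n+1)$-locally zero. So $vy_j=0$ in $\pi_{d'}(V\otimes\TC(R_0))$ by (d) for $\Phi_0$, and hence $vy=0$. By Proposition~\ref{prop:image} for $R'$ and by (b), the image of $y_j$ in $\pi_d(F\otimes\Phi_j(R'))$ is $w^b(\gamma(\chi_j)-\gamma(\chi_{j_0}))$. By (c) and Proposition~\ref{prop:limit}, the image of $y$ in $\pi_d(F\otimes\TR(R'))$ is $w^b(\delta_r-\eta)$. So we can take $z=y$.

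\emph{The case $m=n+1$.} Here $y_j$ is $T(n)$-locally zero. So it maps to zero in $\pi_d(F\otimes\TC(R'_0))$ by (b) for $\Phi_0$, and hence $y$ maps to zero in $\pi_d(F\otimes\TR(R'))$. By Proposition~\ref{prop:image} for $R$ and by (d), the image of $vy_j$ in $\pi_{d'}(V\otimes\Phi_j(R))$ is $vw^b(\gamma(\chi_j)-\gamma(\chi_{j_0}))$. By (e) and Proposition~\ref{prop:limit}, we have $vy=vw^b(\delta_r-\eta)$ in $\pi_{d'}(V\otimes\TR(R))$. So we can take $z=w^b(\delta_r-\eta)-y$.

\emph{The contradiction.} By Proposition~\ref{prop:purity}, the first condition in~\eqref{eq:z} gives $\bar\varepsilon(z)=0$ in $H^1\cT_R(I_n)$. By naturality and the second condition,
\[
\bar\varepsilon\bigl(w^b(\delta_r-\eta)\bigr)=0\quad\text{in }H^1\cT_{R'}(I_n)\,.
\]
This contradicts the choice of $r$.
\end{proof}

\subsection{Gluing}

The $T(n)$-localization and the $K(n)$-localization of an $L_{n+1}$-local spectrum agree~\cite[\S~6]{HS99}. So the map below is the $T(n)$-localization of $L_{T(n+1)}\bS\to L_{K(n+1)}\bS$.

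\begin{cor}\label{cor:gluing}
Let $n\ge 1$ and let $F$ be a generalized Moore spectrum of type $n$. The map
\[
\pi_1\bigl(F\otimes L_{T(n)}L_{T(n+1)}\bS\bigr)\longrightarrow\pi_1\bigl(F\otimes L_{K(n)}L_{K(n+1)}\bS\bigr)
\]
has infinite kernel. In particular, the fiber of $L_{T(n+1)}\bS\to L_{K(n+1)}\bS$ is not $T(n)$-acyclic.
\end{cor}

\begin{proof}
The classes $\gamma^{(n+1)}(\chi)-\eta$ lie in the kernel by Lemma~\ref{lem:Kn}. They give infinitely many distinct elements by Theorem~\ref{thm:detection}.
\end{proof}

\subsection{Telescope}

\begin{cor}\label{cor:telescope}
For $n\ge 2$, the spectrum $L_{T(n)}L_{T(n+1)}\bS$ is not $K(n)$-local.
\end{cor}

\begin{proof}
If it were, then its unit map would factor through $L_{K(n)}\bS$. By Lemma~\ref{lem:Kn}, all of the classes $\gamma^{(n)}(\chi)$ would have the same image. This contradicts Theorem~\ref{thm:detection}.
\end{proof}

Thus the $T(n+1)$-local sphere, unlike the $K(n+1)$-local sphere, is a counterexample to the telescope conjecture at height $n$.

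\subsection{Splitting}

\begin{cor}\label{cor:splitting}
The $K(1)_*$-vector space $K(1)_*L_{T(2)}\bS$ is infinite-dimensional. In particular, $L_{K(1)}L_{T(2)}\bS$ is not the $K(1)$-localization of a finite spectrum.
\end{cor}

\begin{proof}
Suppose that the dimension is finite. Then $L_{K(1)}L_{T(2)}\bS$ is a dualizable $K(1)$-local spectrum, and its smash product with a type one complex has finite homotopy groups~\cite[\S~8]{HS99}. Since $L_{T(1)}=L_{K(1)}$, this contradicts Theorem~\ref{thm:detection} for $n=1$ and $m=2$.
\end{proof}

\end{document}
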